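\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Nonexistence of entropy solutions]{Nonexistence of entropy solutions for a hyperbolic system of conservation laws in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a system of conservation laws in two space dimensions for which some smooth, compactly supported initial data admit no global entropy solution. The flux is smooth and has at most linear growth, the characteristic speeds are bounded, and there is a strictly convex entropy with quadratic growth. The data can be taken arbitrarily small in $L^\infty$ and in $BV$, and all locally square integrable entropy solutions are ruled out. For suitable small, continuous $BV$ data there is no entropy solution on any time interval.
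\end{abstract}

\maketitle

\section{Introduction}
We are concerned with the existence of solutions to the system of conservation laws
\begin{equation}\label{e:cl}
 \partial_t U+\partial_x F_1(U)+\partial_y F_2(U)=0,\qquad U=\bar U\ \text{ at $t=0$}.
\end{equation}
The unknown $U$ takes values in an open convex set $\cO\subseteq\R^n$ and the fluxes $F_j:\cO\to\R^n$ are smooth. We assume that the system has a strictly convex entropy, that is, there are smooth functions $\eta,q_1,q_2:\cO\to\R$ such that
\begin{equation}\label{e:pair}
 Dq_j=D\eta\,DF_j,\qquad D^2\eta>0 .
\end{equation}
The system is then symmetrizable hyperbolic, and smooth data generate a classical solution for a short time. Once singularities have formed, one looks for an entropy solution. If
\begin{equation}\label{e:growth}
 C^{-1}|U|^2\le\eta(U)\le C|U|^2,\qquad |F_j(U)|\le C|U|,\qquad |q_j(U)|\le C|U|^2 ,
\end{equation}
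then the largest class in which this notion makes sense is $L^2_\loc$.

\begin{definition}\label{d:es}
Let $\Omega\subseteq\R^2$ be open. An entropy solution of~\eqref{e:cl} on $[0,T[\times\Omega$ is a function $U\in L^2_\loc([0,T[\times\Omega;\cO)$ such that
\begin{gather*}
 \int_0^T\!\!\int_\Omega U\partial_t\varphi+F_1(U)\partial_x\varphi+F_2(U)\partial_y\varphi
 +\int_\Omega\bar U\varphi(0,\cdot)=0,\\
 \int_0^T\!\!\int_\Omega \eta(U)\partial_t\varphi+q_1(U)\partial_x\varphi+q_2(U)\partial_y\varphi
 +\int_\Omega\eta(\bar U)\varphi(0,\cdot)\ge0
\end{gather*}
for every nonnegative $\varphi\in\mathcal C^\infty_c([0,T[\times\Omega)$.
\end{definition}

Global entropy solutions exist for scalar equations in any dimension, by the theorem of Kruzhkov~\cite{Kruzhkov}. They also exist for strictly hyperbolic systems in one space dimension when the data have small total variation, by the theorems of Glimm~\cite{Glimm} and of Bianchini and Bressan~\cite{BB}. For systems in several space dimensions existence has been a basic open question, see the book by Dafermos~\cite{Dafermos}. Rauch~\cite{Rauch} showed that $BV$ estimates fail in general.

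This question is one of the motivations for the study of linear transport with rough coefficients. Ambrosio's theorem on $BV$ vector fields~\cite{Ambrosio} led to existence results for the multidimensional Keyfitz--Kranzer system~\cite{AD,ABD}, see also the notes by De Lellis~\cite{DeLellis}. With such applications in view, Crippa, Donadello and Spinolo~\cite{CDS} extended the linear theory to initial-boundary value problems, and showed that uniqueness is lost if the $BV$ regularity degenerates at the boundary.

Our main result shows that for general nonlinear systems existence itself is lost.

\begin{theorem}\label{t:main}
There are an open convex set $\cO\subseteq\R^{13}$ containing the origin and smooth functions $F_1,F_2,\eta,q_1,q_2$ on $\cO$ such that
\begin{itemize}
\item[i)] conditions~\eqref{e:pair} and~\eqref{e:growth} hold;
\item[ii)] the characteristic speeds are bounded on $\cO$;
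\item[iii)] for every $\eps>0$ there are $R\in\,]0,\eps[$ and $\bar U\in\mathcal C^\infty_c(B_R;\cO)$, with
$$\|\bar U\|_{L^\infty}+\|\nabla\bar U\|_{L^1}\le\eps,$$
for which~\eqref{e:cl} has no entropy solution on $[0,R[\times B_R$.
\end{itemize}
\end{theorem}

We add three comments. First, Definition~\ref{d:es} involves no boundary condition. The theorem therefore applies to the Cauchy problem in $\R^2$, and also to any initial-boundary value problem in a domain containing $B_R$. By adding variables with zero flux and slicing, one obtains examples in all higher dimensions.

Second, the boundary of $\cO$ plays no role. The set $\cO$ constrains only six of the unknowns, and these solve linear transport equations with constant coefficients.

Third, entropy solutions are stable under convergence in $L^2_\loc$. Hence, for the data in iii), no approximation scheme that is consistent with the equation and with the entropy inequality can converge in $L^2_\loc$, not even along a subsequence.

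If the data are not required to be smooth, local existence fails as well.

\begin{corol}\label{c:local}
Consider the system of Theorem~\ref{t:main}. For every $\eps>0$ there is a compactly supported $\bar U\in\mathcal C^0\cap W^{1,1}(\R^2;\cO)$, smooth outside the origin, such that $\|\bar U\|_{L^\infty}+\|\nabla\bar U\|_{L^1}\le\eps$ and~\eqref{e:cl} has no entropy solution on $[0,T[\times\R^2$ for any $T>0$.
\end{corol}

We know of no earlier nonexistence result under assumptions~\eqref{e:pair} and~\eqref{e:growth}. The closest negative results are the following.
\begin{itemize}
\item Bressan~\cite{Bressan} proved that a two-dimensional Keyfitz--Kranzer system is ill-posed for $L^\infty$ data, because the natural approximate solutions oscillate. His argument concerns a particular class of solutions and does not rule out every entropy solution.
\item Already in one space dimension, solutions may blow up in the sup norm (Jenssen~\cite{Jenssen}) or concentrate into Dirac masses (Keyfitz and Kranzer~\cite{KK}, Brenier~\cite{Brenier}). In Theorem~\ref{t:main} unbounded solutions are admitted, and Dirac masses are incompatible with the $L^2$ bound given by the entropy. See also Proposition~\ref{p:visc}.
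\item De Lellis and Sz\'ekelyhidi~\cite{DS} and Chiodaroli, De Lellis and Kreml~\cite{CDK} showed that entropy solutions of the Euler equations are not unique.
\item Fjordholm, K\"appeli, Mishra and Tadmor~\cite{FKMT} observed numerically that approximate solutions need not converge to an entropy solution, and argued in favor of DiPerna's measure-valued solutions~\cite{DiPerna85}. Theorem~\ref{t:main} proves that a general existence theory does require a wider notion than Definition~\ref{d:es}.
\end{itemize}
Our system is designed for the purpose and it is not strictly hyperbolic. The theorem does not decide existence for the Euler equations or for the Keyfitz--Kranzer system, and it does not concern weak solutions that violate the entropy inequality.

Here is the idea of the proof. Eight of the unknowns are transported with constant velocities, and they switch on and off the fluxes of the other five. A smooth solution first forms a singularity. Then come infinitely many stages, which accumulate backward in time at the singular instant. Stage $k$ leaves a number on almost every horizontal line of the strip $0<y<2^{-k}$, and this number is read as a bit if it is close to $0$ or to $1$. The next stage works in a strip twice as high: it copies the bits to the lower half and their negations to the upper half. An input that is not a bit becomes one in at least one of the two halves. We show that every entropy solution obeys these rules. The bit on the line $y$ should then change whenever a single binary digit of $y$ is changed, and no measurable function behaves in this way.

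Several ingredients are borrowed. Cascades from fine to coarse scales go back, in this context, to Depauw~\cite{Depauw}. The examples in~\cite{CDS} run such cascades along a direction other than time, and so do we. The final obstruction is the one behind Tsirelson's equation without strong solutions~\cite{Tsirelson}, in the discrete form studied by Yor~\cite{Yor}. Tao~\cite{Tao} programmed an evolution equation by a self-similar sequence of gates in order to obtain blow-up. To control an arbitrary entropy solution we use the relative entropy method of Dafermos~\cite{Dafermos79} and DiPerna~\cite{DiPerna79}.

\subsection*{Outline}
In \S~\ref{s:pre} we recall weak-strong uniqueness in the form we need. In \S~\ref{s:proof} we deduce Theorem~\ref{t:main} and Corollary~\ref{c:local} from a counter-example for a non-autonomous system. That counter-example is constructed in \S~\ref{s:cex}.

\subsection*{Notation}
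\begin{itemize}
\item $B_R$: the open disk in $\R^2$ with radius $R$, centered at the origin.
\item $|\cdot|$: the Euclidean norm of a vector or a matrix, or the Lebesgue measure of a set.
\item $w=(\theta,z,u,v)\in\R\times\R\times\R\times\C$: a point of $\R^5$. A $2\times2$ matrix is regarded as the $5\times5$ matrix which acts on $(z,u)$ and annihilates $\theta$ and $v$.
\item $\nabla_w$, $D^2_w$: the gradient and the Hessian with respect to $w$ only.
\item Limits in time of a weak solution are taken outside a negligible set of times.
\end{itemize}

\section{Weak-strong uniqueness for systems with gradient flux}\label{s:pre}
Let $A(\tau)$ and $B(\tau)$ be symmetric $2\times 2$ matrices and let $N(\tau,y,w)$ be a real function. We assume that $A$, $B$ and $N$ are smooth and bounded, together with all their derivatives. We consider the system
\begin{equation}\label{e:red}
 \partial_\tau w+\partial_x\nabla_wG(\tau,y,w)+\partial_y\big(B(\tau)w\big)=0,
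 \qquad G:=\tfrac12\,w\cdot A(\tau)w+N(\tau,y,w).
\end{equation}
An entropy solution of~\eqref{e:red} on an open subset of $\R^3$ is a distributional solution $w\in L^2_\loc$ which satisfies
\begin{equation}\label{e:redent}
 \partial_\tau\tfrac12|w|^2+\partial_x\big(w\cdot\nabla_wG-G\big)+\partial_y\big(\tfrac12\,w\cdot Bw\big)\le0 .
\end{equation}
Lipschitz solutions satisfy~\eqref{e:redent} with equality. The next two lemmas are classical, see~\cite{Dafermos79,DiPerna79,Dafermos}.

\begin{lemma}\label{l:cont}
Let $w$ be an entropy solution on $I\times Q$, where $I$ is an open interval and $Q\subseteq\R^2$ is open, and let $\tau_0\in I$. If $w(\tau)\to w_0$ in $L^2_\loc(Q)$ as $\tau\to\tau_0^-$, then the same holds as $\tau\to\tau_0^+$.
\end{lemma}
\begin{proof}
Fix a nonnegative $\varphi\in\mathcal C^\infty_c(Q)$. Up to a negligible set of times, $\int\varphi\,w(\tau)$ is absolutely continuous, and $\int\varphi|w(\tau)|^2$ is the sum of a nonincreasing and an absolutely continuous function. Hence, as $\tau\to\tau_0^+$, we have $w(\tau)\rightharpoonup w_0$ in $L^2_\loc$ and $\limsup\int\varphi|w(\tau)|^2\le\int\varphi|w_0|^2$.
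\end{proof}

\begin{lemma}\label{l:ws}
Let $c,b^+,b^-$ be nonnegative continuous functions of $\tau$ such that $|D^2_wG|\le c$ and $-b^-I\le B\le b^+I$. Let $D$ be the bounded set defined by $\tau_0<\tau<\tau_1$ and
$$
 x_0+\int_{\tau_0}^\tau c<x<x_1-\int_{\tau_0}^\tau c,\qquad
 y_0+\int_{\tau_0}^\tau b^+<y<y_1-\int_{\tau_0}^\tau b^- .
$$
Let $w\in L^2(D)$ be an entropy solution and let $\tilde w$ be a Lipschitz solution on $D$. If $w(\tau)\to\tilde w(\tau_0)$ in $L^2_\loc(]x_0,x_1[\times]y_0,y_1[)$ as $\tau\to\tau_0^+$, then $w=\tilde w$ a.e.\ in $D$.
\end{lemma}
\begin{proof}
We omit the arguments $\tau,y$ of $G$ and we set
\begin{gather*}
 E:=\tfrac12|w-\tilde w|^2,\qquad Q_2:=\tfrac12(w-\tilde w)\cdot B(w-\tilde w),\\
 Q_1:=G(\tilde w)-G(w)-\nabla_wG(w)\cdot(\tilde w-w).
\end{gather*}
Then $|Q_1|\le cE$ and $-b^-E\le Q_2\le b^+E$. From~\eqref{e:redent} and the equations for $w$ and $\tilde w$ we get
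$$
 \partial_\tau E+\partial_xQ_1+\partial_yQ_2\le
 -\partial_x\tilde w\cdot\big(\nabla_wG(w)-\nabla_wG(\tilde w)-D^2_wG(\tilde w)(w-\tilde w)\big)\le CE,
$$
because $D^3_wG$ is bounded. Write the four lateral constraints in the definition of $D$ as $d_i>0$, with $d_1=x-x_0-\int_{\tau_0}^\tau c$ and so on. Let $\varphi=\prod_i\varrho(d_i)$, where $\varrho$ is smooth, nondecreasing and vanishes near $]-\infty,0]$. Then $E\partial_\tau\varphi+Q_1\partial_x\varphi+Q_2\partial_y\varphi\le0$, so that $\frac{d}{d\tau}\int\varphi E\le C\int\varphi E$. Gronwall's lemma gives $\varphi E=0$, and $\varrho$ is arbitrary.
\end{proof}

On a time interval where $B=0$, the function $w(\cdot,\cdot,y)$ is an entropy solution of the corresponding one-dimensional system for a.e.\ $y$. This follows by using a countable dense family of test functions of $(\tau,x)$. The one-dimensional version of Lemma~\ref{l:ws}, which has the same proof, can then be applied on almost every horizontal line separately.

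\section{Proof of Theorem~\ref{t:main}}\label{s:proof}
\subsection{A non-autonomous counter-example}
The following result is proved in \S~\ref{s:cex}.

\begin{propos}\label{p:red}
There are $A,B,N$ as in \S~\ref{s:pre} and a function $\bar w:\{\tau\le0\}\subseteq\R^3\to\R^5$ with the following properties.
\begin{itemize}
\item[a)] $A$, $B$ and $N$ vanish to infinite order at $\tau=0$. Moreover $|A|,|B|,|D^2N|\le1/100$, where $D^2N$ is the Hessian in all the variables.
\item[b)] $\bar w$ is continuous, vanishes at the origin and is smooth for $\tau<0$. Near the origin it solves~\eqref{e:red} for $\tau<0$.
\item[c)] For no $d>0$ is there an entropy solution of~\eqref{e:red} on $]-d,d[^3$ which coincides with $\bar w$ for $\tau<0$.
\end{itemize}
\end{propos}

\subsection{Construction of the system}
The unknown is $U=(\alpha,\sigma,\beta,m)$, where $\alpha$ and $\beta$ are symmetric $2\times2$ matrices, $\sigma\in\R^2$ and $m\in\R^5$. We write $P=(\alpha,\sigma,\beta)$ and we set
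$$
 \cO:=\big\{|\alpha|<\tfrac14,\ |\beta|<\tfrac14\big\}\subseteq\R^{13},\qquad
 L(P,w):=\tfrac12|w|^2+\tfrac12\,w\cdot(\alpha+\beta)w+N(\sigma,w).
$$
Since $\frac13I\le D^2_wL\le2I$, the relation $m=\nabla_wL(P,w)$ defines $w$ as a smooth function of $U\in\cO$. Our system is
\begin{equation}\label{e:sys}
\left\{
\begin{array}{l}
 \partial_t\alpha+\partial_x\alpha=0,\qquad \partial_t\sigma+\partial_x\sigma=0,\qquad\partial_t\beta+\partial_y\beta=0,\\[3pt]
 \partial_tm+\partial_x\big(\alpha w+\nabla_wN(\sigma,w)\big)+\partial_y(\beta w)=0 .
\end{array}
\right.
\end{equation}
We define
\begin{gather*}
 q_1:=\tfrac12\,w\cdot\alpha w+w\cdot\nabla_wN-N+\tfrac12|\alpha|^2+\tfrac12|\sigma|^2,\qquad
 q_2:=\tfrac12\,w\cdot\beta w+\tfrac12|\beta|^2,\\
 \eta:=m\cdot w-L+\tfrac12|P|^2=\tfrac12|w|^2+q_1+q_2 .
\end{gather*}
Then $\partial_m\eta=w$ and $\partial_P\eta=P-\partial_PL$, and differentiating $q_j$ gives $Dq_j=D\eta\,DF_j$. If $\dot U=(\dot P,\dot m)$ and $\dot w$ is the derivative of $w$ in the direction $\dot U$, then
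$$
 D^2\eta[\dot U,\dot U]=D^2_wL[\dot w,\dot w]+|\dot P|^2-D^2_\sigma N[\dot\sigma,\dot\sigma],
$$
because $L$ is affine in $(\alpha,\beta)$. This is positive for $\dot U\neq0$, so~\eqref{e:pair} holds.

By property a) we have $|\nabla_wN|\le|\sigma|/100$ and $|N|\le|\sigma|^2/200$. Hence both $\eta$ and $|U|^2$ are comparable to $|P|^2+|w|^2$, and~\eqref{e:growth} follows. Finally, the matrix $\xi_1DF_1+\xi_2DF_2$ is block triangular. Its eigenvalues are $\xi_1$, $\xi_2$ and those of $(\xi_1(\alpha+D^2_wN)+\xi_2\beta)(D^2_wL)^{-1}$, so they are bounded for $|\xi|=1$. This proves i) and ii).

\subsection{Conclusion of the proof of Theorem~\ref{t:main}}
We prove iii) in three steps. Throughout, we use the variable
$$\tau:=t-x-y .$$

{\sc Step 1:} we define the datum. Let $d>0$ be small. It is convenient to take $t=-d$ as initial time. We prescribe there
$$
 P=\chi_1(x,y)\,\big(A(\tau),(\tau,y),B(\tau)\big),\qquad w=\chi_2(x,y)\,\bar w(\tau,x,y),\qquad m=\nabla_wL(P,w).
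$$
The cut-off functions take values in $[0,1]$. The function $\chi_1\in\mathcal C^\infty_c(]-5d,5d[^2)$ equals $1$ on $[-4d,4d]^2$, and $\chi_2\in\mathcal C^\infty_c(]-d/3,d/3[^2)$ equals $1$ on $[-d/4,d/4]^2$. On the support of $\chi_2$ we have $\tau=-d-x-y<0$. Hence the datum $\bar U$ is smooth and compactly supported in $B_{8d}$. By a) and b), $\|\bar U\|_{L^\infty}\to0$ as $d\to0$.

{\sc Step 2:} we show that there is no entropy solution on $[-d,d[\times B_{8d}$. Suppose that $U$ is one. The first line of~\eqref{e:sys} gives
$$
 \alpha=A(\tau),\qquad\sigma=(\tau,y),\qquad\beta=B(\tau)\qquad\text{for $|t|<d$ and $|x|,|y|<2d$}.
$$
In the coordinates $(\tau,x,y)$ the operators $\partial_t$, $\partial_x$, $\partial_y$ become $\partial_\tau$, $\partial_x-\partial_\tau$, $\partial_y-\partial_\tau$. The last equation in~\eqref{e:sys} thus becomes~\eqref{e:red}. The entropy inequality becomes~\eqref{e:redent}, since $\alpha,\sigma$ do not depend on $x$ and $\beta$ does not depend on $y$ in these coordinates.

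For $|x|,|y|<d/4$ we extend $w$ to $t<-d$ by setting $w=\bar w$. When we integrate by parts in the region $t<-d$, the boundary terms cancel the initial terms in Definition~\ref{d:es}. So $w$ is an entropy solution of~\eqref{e:red} on $]-2d,d/2[\times]-d/4,d/4[^2$, and it equals $\bar w$ for $\tau<-3d/2$. We apply Lemma~\ref{l:ws} with $c=b^\pm=1/50$, $\tau_0=-7d/4$ and any $\tau_1<0$. We find that $w=\bar w$ on $]-2d,0[\times]-d/8,d/8[^2$, which contradicts c).

{\sc Step 3:} we rescale. We shift the initial time back to $0$ and choose $d$ so that $\|\bar U\|_{L^\infty}\le\eps/2$. The problem is invariant under the dilations $(t,x,y)\mapsto\lambda(t,x,y)$, and these multiply $\|\nabla\bar U\|_{L^1}$ by $\lambda$. For $\lambda$ small we obtain iii) with $R=8\lambda d$. \hfill\qed

\subsection{Proof of Corollary~\ref{c:local}}
For $j\ge1$, let $\bar U_j$ and $R_j$ be given by iii) with $4^{-j-1}\min\{\eps,1\}$ in place of $\eps$. We translate $\bar U_j$ so that its disk is centered at $(2^{-j},0)$. These disks are disjoint and accumulate only at the origin, and the sum $\bar U$ of the translated data converges uniformly and in $W^{1,1}$. An entropy solution on $[0,T[\times\R^2$ would restrict to an entropy solution over the $j$-th disk. This is impossible when $R_j<T$. \hfill\qed

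\section{The counter-example}\label{s:cex}
\subsection{Gates and a preliminary result}\label{ss:gates}
For $\tau>0$ the coefficients of~\eqref{e:red} are assembled from \emph{gates}, each of which occupies a time interval $J$. Given $S>0$, let $s:J\to[0,S]$ be smooth and nondecreasing, equal to $0$ near the left endpoint and to $S$ near the right endpoint. We obtain all such functions by affine rescalings of a fixed one. There are two kinds of gates.
\begin{itemize}
\item The \emph{$x$-gate} with scale $r$, duration $S$ and potential $g(s,y,w)$ is given by $G=r\,s'(\tau)\,g(s(\tau),y,w)$ and $B=0$. In the variables $s$ and $X=x/r$, system~\eqref{e:red} reads $\partial_sw+\partial_X\nabla_wg=0$.
\item A \emph{$y$-gate} is given by $G=0$ and $B=\rho\,s'(\tau)\,e\otimes e$, where $S=1$, $\rho\in\R$ and $e$ is a unit vector in the $(z,u)$-plane. For every distributional solution, it translates the component $e\cdot w$ by $\rho$ in the $y$-direction and leaves the orthogonal components unchanged.
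\end{itemize}
All fluxes vanish near the endpoints of $J$, so any solution is independent of $\tau$ there. The states before and after a gate are therefore well defined, and they are attained in the strong sense required by Lemma~\ref{l:ws}.

The next lemma provides a linear gate which turns an arbitrary input into a smooth output.

\begin{lemma}\label{l:filter}
There are $\kappa\in\,]0,1[$, $a\in\mathcal C^\infty_c(]0,4[)$ with $\int|a'|\le\log2$, and $K\in\mathcal C^\infty_c(\R)$ such that
\begin{equation}\label{e:K}
 |K'+\kappa|<\kappa/100\qquad\text{on $[1/2,7/2]$}
\end{equation}
and the following holds. Consider the $x$-gate with duration $4$ and potential
\begin{equation}\label{e:read}
 g^{\rm read}:=\tfrac12\big(z\cos a(s)+u\sin a(s)\big)^2 .
\end{equation}
If $(z,u)$ is a square integrable solution on a horizontal line, with compact support in $X$, and $(z,u)=(z_0,0)$ before the gate, then $u=K*z_0$ after the gate.
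\end{lemma}
\begin{proof}
We take $a=\kappa a_0$, where $a_0\in\mathcal C^\infty_c(]0,4[)$ satisfies $a_0''=1$ on $[1/2,7/2]$. The functions $p=z\cos a+u\sin a$ and $q=-z\sin a+u\cos a$ solve
\begin{equation}\label{e:pq}
 \partial_sp+\partial_Xp=a'q,\qquad\partial_sq=-a'p .
\end{equation}
By iterating Duhamel's formula we find that the final value of $u$ is
$$
 \sum_{n\text{ odd}}(-1)^{\frac{n+1}2}\int_{0<s_1<\dots<s_n<4}
 z_0\big(X-(s_1-s_2+\dots+s_n)\big)\prod_{i=1}^na'(s_i)\,ds_i .
$$
We substitute $s_i=Y+t_i$, where $Y=s_1-s_2+\dots+s_n$. As $n$ is odd, $t_1-t_2+\dots+t_n=0$, and this determines $t_n$. The $n$-th integral becomes $K_n*z_0$, where $K_1=a'$ and
$$
 K_n(Y)=\int_{t_1<\dots<t_n}\ \prod_{i=1}^na'(Y+t_i)\ dt_1\cdots dt_{n-1}.
$$
The function $K_n$ is supported in $[0,4]$. The domain of integration does not depend on $Y$, so
$$
 \|K_n^{(j)}\|_{L^\infty}\le n^j\,\big(\kappa\|a_0'\|_{\mathcal C^j}\big)^n\,\frac{4^{n-1}}{(n-1)!}.
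$$
Hence $K:=\sum_{n\text{ odd}}(-1)^{(n+1)/2}K_n$ is smooth and $K'=-\kappa a_0''+O(\kappa^3)$ uniformly. It suffices to take $\kappa$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{p:red}}
The proof has five parts:
\begin{enumerate}
\item in \S~\ref{sss:neg} we define the coefficients for $\tau\le0$ and the solution $\bar w$;
\item in \S~\ref{sss:pos} we define the coefficients for $\tau>0$;
\item in \S~\ref{sss:loc} we localize an arbitrary entropy solution;
\item in \S~\ref{sss:stage} we compute the effect of one stage;
\item in \S~\ref{sss:end} we reach a contradiction.
\end{enumerate}
We use the scales
$$
 r_k:=2^{-k^2},\qquad\rho_k:=2^{-k},\qquad\lambda_k:=2^{-k-3}
$$
for the variables $x$, $y$ and $\theta$, respectively.

\subsubsection{Construction for negative times}\label{sss:neg}
For $k\ge3$ we set $X_k(\theta):=(\theta-2^{-k})/\lambda_k$. We fix a smooth nondecreasing function $\iota$ with $\iota=0$ on $]-\infty,1/4]$ and $\iota=1$ on $[1/2,+\infty[$. For $\theta>0$ we define
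$$
 \Xi:=\big(1-\iota(X_k)\big)\,r_{k+1}X_{k+1}+\iota(X_k)\,r_kX_k\qquad\text{if $2^{-k}\le\theta\le2^{1-k}$},
$$
where the formula with $k=3$ is used for all $\theta\ge1/8$. Consecutive formulas agree near the common endpoint. Where $1/4\le X_k\le1/2$ we have $r_kX_k\ge r_k/4>9r_{k+1}\ge r_{k+1}X_{k+1}$. It follows that $\Xi'>0$ for $\theta>0$. Also, $|\Xi^{(j)}|\le C_j2^{jk}r_k$ on $[2^{-k},2^{1-k}]$. The odd extension of $\Xi$ is therefore a smooth increasing bijection of $\R$. Its inverse $\theta_0$ is continuous, is smooth outside the origin, and satisfies
\begin{equation}\label{e:affine}
 \theta_0(r_kX)=2^{-k}+\lambda_kX\qquad\text{for $1/2\le X\le4$}.
\end{equation}

For $\tau<0$ let $\gamma(\tau):=c_0e^{1/\tau}$, with $c_0>0$ small, and let $\gamma(0):=0$. For $\tau\le 0$ we set $A=B=0$ and $N=\gamma'(\tau)f(\theta)$, where $f\in\mathcal C^\infty_c(\R)$ equals $\theta^3/6$ on $[-1,1]$. We define $\bar w:=(\bar\theta,0,0,0)$ by the relation
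$$
 x=\Xi(\bar\theta)+\gamma(\tau)\,\bar\theta .
$$
The function $\bar\theta$ is continuous for $\tau\le0$. For $\tau<0$ it is smooth and satisfies $\partial_\tau\bar\theta+\gamma'\bar\theta\,\partial_x\bar\theta=0$, which is~\eqref{e:red} where $|\bar\theta|<1$. This proves b). At $\tau=0$ the function $\bar w$ equals
$$w_0(x):=(\theta_0(x),0,0,0).$$

\subsubsection{Construction for positive times}\label{sss:pos}
We proceed in three steps.

{\sc Step 1:} we fix the parameters and the cut-off functions. Let $\kappa$ be as in Lemma~\ref{l:filter} and let $\mu\in\,]0,1/2[$ be a constant, chosen in~\eqref{e:mu} below. We set
\begin{equation}\label{e:par}
 V_k:=2^{-6k},\qquad
 \delta_k:=\kappa\mu\Big(\frac{r_{k+1}}{r_k}\Big)^2V_{k+1},\qquad
 \ell_k:=\frac{\mu\delta_k\lambda_k}{V_k},
\end{equation}
so that $\delta_k=\kappa\mu2^{-10k-8}$ and $\ell_k=\kappa\mu^22^{-5k-11}$. We only consider $k\ge k_0$, where $k_0$ depends on $\mu$ and is so large that
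\begin{equation}\label{e:order}
 \delta_k\le V_k\le\ell_k,\qquad\delta_k\le\mu\lambda_k,\qquad10\,r_{k+1}<\mu\,r_k .
\end{equation}
We choose the following smooth functions. All of them except $\chi$ take values in $[0,1]$.
\begin{itemize}
\item $\chi$ is supported in $]-1,1[$, equals the identity near $0$, and $|\chi'|\le1$.
\item $\psi$ equals $1$ on $[0,2]$ and $0$ on $[3,+\infty[$.
\item $\omega$ is supported in $]1/2,2[$ and equals $1$ near $1$.
\item $\phi_0$ equals $0$ on $]-\infty,1/4]$ and $1$ on $[1/3,+\infty[$, and $\phi_1(\xi):=\phi_0(1-\xi)$.
\item $\zeta$ is supported in $]1-\mu,3+\mu[$ and equals $1$ on $[1,3]$. It satisfies $|\zeta'|\le C/\mu$ and $|\zeta''|\le C/\mu^2$ with an absolute constant $C$.
\item $\pi_{k,0}$ is supported in $]0,\rho_{k+1}[$, equals $1$ on $[4^{-k},\rho_{k+1}-4^{-k}]$, and has $j$-th derivative bounded by $C_j4^{jk}$. We set $\pi_{k,1}(y):=\pi_{k,0}(y-\rho_{k+1})$.
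\end{itemize}

{\sc Step 2:} we define two nonlinear potentials,
\begin{align}
 g_k^{\rm amp}&:=\mu\,\delta_k^2\,\Big[\sum_{j=0,1}\pi_{k,j}(y)\,\phi_j\Big(\frac u{\delta_k}\Big)\Big]\,
 \zeta\big(X_k(\theta)\big)\,\psi\Big(\frac{|v|}{V_k}\Big)\,
 \chi\Big(\frac{\Re(v\,e^{-i\theta/\ell_k})}{\delta_k}\Big),\label{e:amp}\\
 g_k^{\rm write}&:=\mu\,V_k^2\,\big(\pi_{k,0}(y)+\pi_{k,1}(y)\big)\,
 \omega\Big(\frac{|v|}{V_k}\Big)\,\chi\Big(\frac z{V_k}\Big).\label{e:write}
\end{align}
Consider the four factors that follow $\mu\delta_k^2$ in~\eqref{e:amp}. By~\eqref{e:order}, on the set $|v|\le3V_k$ their first and second derivatives in $w$ are bounded by $C/\delta_k$ and $C/\delta_k^2$, respectively. The same holds in~\eqref{e:write} with $V_k$ in place of $\delta_k$. Consequently
\begin{equation}\label{e:speed}
 |D^2_wg_k^{\rm amp}|\le C_1\mu,\qquad|D^2_wg_k^{\rm write}|\le C_1\mu ,
\end{equation}
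where $C_1$ depends neither on $\mu$ nor on $k\ge k_0$. We now fix $\mu$ so that
\begin{equation}\label{e:mu}
 \mu':=(1+2C_1)\mu\le1/60 .
\end{equation}

{\sc Step 3:} we define the stages. Stage $k$ occupies the time interval $[\frac1{k+1},\frac1k]$, so it comes after stage $k+1$. We divide this interval into seven equal parts, which carry the following gates in this order. All the $x$-gates have scale $r_k$.
\begin{itemize}
\item[G1.] The $y$-gate translating $z+u$ by $\rho_{k+1}$.
\item[G2.] The $y$-gate translating $u$ by $-2\rho_k$.
\item[G3.] The $x$-gate with potential $g^{\rm read}$ and duration $4$.
\item[G4.] The $y$-gate translating $z$ by $-2\rho_k$.
\item[G5.] The $x$-gate with potential $g_k^{\rm amp}$ and duration $1$.
\item[G6.] The $x$-gate with potential $g_k^{\rm write}$ and duration $1$.
\item[G7.] The $y$-gate translating $u$ by $-2\rho_k$.
\end{itemize}
The $y$-gates define $B$, gate G3 defines $A$, and gates G5 and G6 define $N$. For $\tau\ge1/k_0$ we set all the coefficients equal to zero.

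During stage $k$, the derivatives of order $j\ge0$ of $B$ are bounded by $C_jk^{2j+2}2^{-k}$, and those of $A$ and $N$ by $C_j2^{C_jk}2^{-k^2}$. These bounds tend to zero as $k\to\infty$. Hence the coefficients are smooth across $\tau=0$ and vanish there to infinite order. Taking $k_0$ large and $c_0$ small, we obtain a).

\subsubsection{Localization of entropy solutions}\label{sss:loc}
To prove c), assume by contradiction that $w$ is an entropy solution on $]-d,d[^3$ which equals $\bar w$ for $\tau<0$. After reducing $d$, we have $w\in L^2$. By Lemma~\ref{l:cont}, $w(\tau)\to w_0$ in $L^2_\loc$ as $\tau\to0^+$. From now on $k$ is large, depending on $d$. All the identities hold almost everywhere in a fixed neighborhood of $(x,y)=(0,0)$; stage $k$ only uses them for $|x|\le20r_k$ and $|y|\le10\rho_k$.

First, we claim that
\begin{equation}\label{e:locx}
 w=w_0\qquad\text{for $|x|>10\,r_k$ and $0<\tau<1/k$}.
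\end{equation}
Indeed, $Aw_0=Bw_0=0$. If $|x|>4r_k$ and $j\ge k$, then $g_j^{\rm amp}$ vanishes near $w_0(x)$, by~\eqref{e:affine} and the monotonicity of $\theta_0$. The potential $g_j^{\rm write}$ vanishes near $v=0$. So $w_0$ is a stationary Lipschitz solution for $4r_k<|x|<d$ and $0<\tau<1/k$. By~\eqref{e:speed} and~\eqref{e:mu},
$$
 \int_0^{1/k}\sup_{y,w}|D^2_wG|\,d\tau\le\sum_{j\ge k}5r_j\le6r_k ,
$$
and~\eqref{e:locx} follows from Lemma~\ref{l:ws}.

Second, we claim that
\begin{equation}\label{e:locy}
 z=u=0\qquad\text{for $y>\rho_k$ and $0<\tau<1/k$}.
\end{equation}
Let $b^+(\tau)\ge0$ be the largest eigenvalue of $B(\tau)$ and let $Y(\tau):=\int_0^\tau b^+$. Only the gates G1 contribute to $Y$. Hence, from the end of G1 to the end of stage $j$, we have $Y=\sum_{l\ge j}\rho_{l+1}=\rho_j$. The nonlinear potentials of stage $j$ vanish for $y\ge\rho_j$. Therefore $N\equiv0$ in the region $\{\tau>0,\ y>Y(\tau)\}$. There $\partial_\tau\theta=0$ and $\partial_\tau v=0$, so $(0,z,u,0)$ is an entropy solution of the linear system obtained by dropping $N$. Its initial value is zero. Lemma~\ref{l:ws}, with $y_0=0$ and $\tilde w=0$, gives~\eqref{e:locy}.

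By~\eqref{e:locy}, each of the gates G2, G4 and G7 of stage $k$ \emph{clears} the component it acts on: after the gate, that component vanishes for $y>-\rho_k$.

\subsubsection{The effect of one stage}\label{sss:stage}
We first define the number that stage $k$ leaves on a line. Integrating over the time interval of its gate G6, we set
$$
 h_k(X,y):=\int\partial_zg_k^{\rm write}\big(y,w(\tau,r_kX,y)\big)\,s'(\tau)\,d\tau .
$$
By~\eqref{e:write} and~\eqref{e:locx},
\begin{equation}\label{e:h}
 |h_k|\le\mu V_k,\qquad h_k=0\ \text{ unless $|X|\le10$ and $0<y<\rho_k$}.
\end{equation}
Gate G4 clears $z$, gate G5 does not act on $z$, and gate G7 clears $u$. Hence, at the end of stage $k$,
\begin{equation}\label{e:out}
 z(r_kX,y)=-\partial_Xh_k(X,y),\qquad u=0\qquad\text{for $y>-\rho_k$}.
\end{equation}
We define the measurable function
$$
 M_k(y):=\frac1{2\mu V_k}\int h_k(X,y)\,dX,\qquad0<y<\rho_k .
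$$

\begin{lemma}\label{l:rule}
Let $j\in\{0,1\}$. For a.e.\ $y$ such that $\pi_{k,j}(y)=1$ the following holds. Set $M:=M_{k+1}(y-j\rho_{k+1})$, and suppose that $\phi_j$ equals a constant $\mathsf b\in\{0,1\}$ on $[M-\frac1{10},M+\frac1{10}]$. Then
$$|M_k(y)-\mathsf b|\le1/10 .$$
\end{lemma}
\begin{proof}
We follow the solution through stage $k$, using the variable $X=x/r_k$.

{\sc Step 1:} gates G1 and G2. Gate G1 replaces $z(x,y)$ with
$$
 \tfrac12(z+u)(x,y-\rho_{k+1})+\tfrac12(z-u)(x,y).
$$
We apply~\eqref{e:h} and~\eqref{e:out} to stage $k+1$, and we recall that G2 clears $u$. After G2 we thus have, on the line $y$,
$$
 u=0,\qquad z=-\partial_XH,\qquad\text{where}\quad
 H(X):=\frac{r_{k+1}}{2r_k}\,h_{k+1}\Big(\frac{r_kX}{r_{k+1}},\,y-j\rho_{k+1}\Big).
$$
By~\eqref{e:order}, $H$ is supported in $[-\mu,\mu]$. By~\eqref{e:par} and~\eqref{e:h},
$$
 \kappa\int H\,dX=\delta_kM,\qquad\kappa\int|H|\,dX\le10\,\delta_k .
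$$

{\sc Step 2:} gates G3 and G4. By~\eqref{e:locx} we can apply Lemma~\ref{l:filter}. After G3 we have $u=-K'*H$, which is a smooth function of $X$. By~\eqref{e:K},
\begin{equation}\label{e:probe}
 \Big|\frac{u(X)}{\delta_k}-M\Big|<\frac1{10}\qquad\text{for $1\le X\le3$}.
\end{equation}
Then G4 clears $z$. The gates G1--G4 do not act on $\theta$ and $v$. So, by~\eqref{e:locx} for stage $k+1$, the state on our line before G5 is
\begin{equation}\label{e:before}
 \big(\theta_0(r_kX),\,0,\,u(X),\,0\big)\qquad\text{for $|X|>\mu$}.
\end{equation}
This is a Lipschitz function for $\mu<|X|<20$.

{\sc Step 3:} gate G5. On the intervals $]-20,-\mu[$, $]\mu,1-\mu[$ and $]3+\mu,20[$, the factor $\zeta$ makes $g_k^{\rm amp}$ vanish near the state~\eqref{e:before}. That state is therefore a stationary solution there. If $\mathsf b=0$, the same is true on $]1,3[$, by~\eqref{e:probe}.

If $\mathsf b=1$, we claim that a solution on $]1,3[$ is obtained by keeping $\theta$, $z$ and $u$ stationary and setting
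$$
 v(s,X)=-i\,s\,V_k\,e^{i\theta/\ell_k},\qquad\text{where $\theta=2^{-k}+\lambda_kX$ and $0\le s\le1$}.
$$
Indeed, we have $|v|\le V_k$ and $\Re(ve^{-i\theta/\ell_k})=0$. Using~\eqref{e:probe}, we see that near these states $g_k^{\rm amp}=\mu\delta_k\Re(ve^{-i\theta/\ell_k})$. The fluxes of $z$ and $u$ thus vanish. The flux of $\theta$ equals $-s\mu\delta_kV_k/\ell_k$, which does not depend on $X$. The flux of $v$ is $\mu\delta_ke^{i\theta/\ell_k}$, and by~\eqref{e:par} its $X$-derivative is $iV_ke^{i\theta/\ell_k}=-\partial_sv$. This proves the claim.

By Lemma~\ref{l:ws} and~\eqref{e:speed}, $w$ coincides with these Lipschitz solutions on the four intervals, each shortened by $C_1\mu$ at both ends. So after G5 we have $|v|=\mathsf bV_k$ on what is left of $]1,3[$, and $v=0$ on what is left of the other three intervals.

{\sc Step 4:} gate G6. On each of the four shortened intervals the state is Lipschitz, $z=0$ and $|v|$ is constant. Since $\chi(0)=0$ and $\chi'(0)=1$, the only flux that can be nonzero is that of $z$, and it equals the constant $\mu V_k\,\omega(|v|/V_k)$. The state is thus a stationary solution. By Lemma~\ref{l:ws}, $w$ coincides with it throughout G6, after a further shortening by $C_1\mu$. We conclude that
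$$
 h_k(X,y)=\mathsf b\,\mu V_k\,\mathbf 1_{[1,3]}(X)\qquad\text{whenever $\operatorname{dist}(X,\{0,1,3\})>\mu'$}.
$$
The remaining values of $X$ form a set of measure $6\mu'$, on which both sides are bounded by $\mu V_k$. Hence $|M_k(y)-\mathsf b|\le6\mu'\le1/10$.
\end{proof}

\subsubsection{Conclusion of the proof}\label{sss:end}
We define $1$-periodic measurable functions $b_k$ and $\epsilon$ by setting, for $0<\xi<1$,
$$
 b_k(\xi):=
 \begin{cases}
  1&\text{if $|M_k(\rho_k\xi)-1|\le1/10$},\\
  -1&\text{if $|M_k(\rho_k\xi)|\le1/10$},\\
  0&\text{otherwise},
 \end{cases}
 \qquad
 \epsilon(\xi):=
 \begin{cases}
  1&\text{if $\xi<1/2$},\\
  -1&\text{if $\xi>1/2$}.
 \end{cases}
$$
Write $M=M_{k+1}(\rho_{k+1}\{2\xi\})$, where $\{\cdot\}$ is the fractional part. By Lemma~\ref{l:rule} and the definition of $\phi_0$ and $\phi_1$, the following rules hold outside a subset of $]0,1[$ of measure at most $4\cdot2^{-k}$:
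\begin{equation}\label{e:rules}
\begin{array}{lll}
 \text{for $\xi<1/2$:}\quad & b_k(\xi)=-1\ \text{ if $M\le1/10$},\quad & b_k(\xi)=1\ \text{ if $M\ge1/2$};\\[3pt]
 \text{for $\xi>1/2$:}\quad & b_k(\xi)=-1\ \text{ if $M\ge9/10$},\quad & b_k(\xi)=1\ \text{ if $M\le1/2$}.
\end{array}
\end{equation}

{\sc Step A:} we estimate $p_k:=|\{\xi\in\,]0,1[\,:b_k(\xi)=0\}|$. Where~\eqref{e:rules} holds, $b_k(\xi)=0$ forces $b_{k+1}(2\xi)=0$. It also forces $M<1/2$ if $\xi<1/2$, and $M>1/2$ if $\xi>1/2$. Since $\xi$ and $\xi+1/2$ have the same value of $M$, we obtain
$$p_k\le\tfrac12\,p_{k+1}+4\cdot2^{-k}.$$
We iterate this inequality and use the bound $p_{k+j}\le1$. This gives $p_k\le6\cdot2^{-k}$.

{\sc Step B:} we derive the contradiction. Where~\eqref{e:rules} holds and $b_{k+1}(2\xi)\ne0$, we have
$$b_k(\xi)=\epsilon(\xi)\,b_{k+1}(2\xi).$$
This identity thus fails on a subset of $]0,1[$ of measure at most $7\cdot2^{-k}$. The map $\xi\mapsto\{2\xi\}$ preserves the Lebesgue measure. Hence, for every $j\ge1$, the function $b_k$ coincides with
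$$
 W_j(\xi):=\epsilon(\xi)\,\epsilon(2\xi)\cdots\epsilon(2^{j-1}\xi)\,b_{k+j}(2^j\xi)
$$
outside a set of measure at most $14\cdot2^{-k}$. For a fixed large $k$ we deduce that
\begin{equation}\label{e:last}
 \int_0^1b_kW_j\,d\xi\ge1-p_k-28\cdot2^{-k}\ge\frac12\qquad\text{for every $j\ge1$}.
\end{equation}

On a dyadic interval of length $2^{1-j}$, the first $j-1$ factors of $W_j$ are constant and the product of the last two has zero mean. As $|W_j|\le1$, it follows that $W_j\rightharpoonup0$ in $L^2(]0,1[)$ as $j\to\infty$. This contradicts~\eqref{e:last}. Property c), and with it Proposition~\ref{p:red}, is proved. \hfill\qed

\subsection{Uniform bounds for the viscous approximations}
We end by showing that the failure of existence for~\eqref{e:red} is not due to a growth of the amplitude.

\begin{propos}\label{p:visc}
Let $A,B,N$ be the coefficients constructed above, and fix $\tau_0<0$ and $\theta^*\in\mathcal C^\infty_c(\R^2)$. For $\nu>0$, let $w^\nu$ solve~\eqref{e:red} with right hand side $\nu\Delta w^\nu$ on $[\tau_0,1]\times\R^2$, with $w^\nu(\tau_0)=(\theta^*,0,0,0)$. Then $\sup_{\nu>0}\|w^\nu\|_{L^\infty}<+\infty$.
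\end{propos}
\begin{proof}
The flux is smooth and globally Lipschitz in $w$, so $w^\nu$ exists and is smooth and bounded. Suppose that the flux of a component vanishes wherever the absolute value of that component exceeds a certain level. By the maximum principle, the component is then bounded by the larger of this level and its initial sup norm. This gives uniform bounds on $\theta$ and on the two components of $v$.

Let $S_k$ be the value of $\max\{\|z\|_{L^\infty},\|u\|_{L^\infty}\}$ at the end of stage $k$. Gates G2, G4 and G7 do not increase this quantity. Gates G1 and G3 at most double it, by the maximum principle applied to $z\pm u$ and to the viscous version of~\eqref{e:pq}. Gates G5 and G6 cannot raise it above $V_k$, by the first part of the proof. Since $4V_{k+1}\le V_k$, we obtain
$$
 S_k\le\max\{4S_{k+1},V_k\}\le\max\{4^jS_{k+j},V_k\}\qquad\text{for every $j\ge1$}.
$$
We have $z=u=0$ for $\tau\le0$. For fixed $\nu$, Duhamel's formula for the heat equation and Gronwall's lemma give
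$$
 S_k\le C_\nu\sup_{0<\tau\le1/k}\|\nabla_wN(\tau)\|_{L^\infty}\le C_\nu' k^2r_k ,
$$
so $4^kS_k\to0$. Hence $S_k\le V_k$. The same estimates bound $z$ and $u$ by $2V_k$ at all times of stage $k$, and for $\tau\ge1/k_0$ they solve the heat equation.
\end{proof}

\end{document}
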